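\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\sE{{\mathscr E}}
\def\sJ{{\mathscr J}}
\def\sL{{\mathscr L}}
\def\sM{{\mathscr M}}
\def\sT{{\mathscr T}}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\hgt{\operatorname{ht}}
\def\gr{\operatorname{gr}}
\def\rk{\operatorname{rk}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sit}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{warn}[thm]{Warning}

\begin{document}
\title{List Decoding Dual BCH Codes of Polynomial Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a polynomial over $\F_q$ from corrupted values of a character. In characteristic $2$, we attach to a received word a computable rank which bounds its distance from the code and obeys an inequality of Johnson type. We deduce that dual BCH codes of length $q$ and degree up to $q^{\Omega(\ep^2)}$ can be list decoded from a fraction $\frac12-\ep$ of worst-case errors in deterministic polynomial time. We then treat the quadratic character, reaching the optimal unique decoding radius $\frac14-o(1)$ for all degrees $o(\sqrt q)$.
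\end{abstract}
\maketitle

\section{Introduction}

We give in this paper a list decoding algorithm for the duals of binary BCH codes. For $q$ a power of $2$, these are the codes
$$C(q,d)=\{\,a\mapsto \Tr g(a)\ :\ g\in\F_q[x],\ \deg g\le d\,\}$$
of length $q$, where $\Tr:\F_q\to\F_2$ is the trace. By the Weil--Carlitz--Uchiyama bound, every nonconstant codeword has weight $q/2+O(d\sqrt q)$; see \cite[Ch.~9]{ms}. For $d=o(\sqrt q)$, the Johnson bound then shows that only $O(\ep^{-2})$ codewords lie within distance $(\frac12-\ep)q$ of any given word. The problem is to find them. Exhaustive search takes time $q^{\Theta(d)}$, and when $d$ is a power of $q$, even the correction of a small constant fraction of errors in polynomial time is a recent result of Kopparty \cite{ko}. To our knowledge, no polynomial-time algorithm has passed the unique decoding radius $\frac14$ for such $d$.

Our main theorem reaches every radius below $\frac12$ for codes of polynomial dimension. We give it first in a convenient form. Theorem \ref{t-general} describes the full trade-off between degree and radius, and shows for instance that the radius $\frac14$ is passed as soon as $d=o(q^{1/6})$.

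\begin{thm}\label{t-main}
Let $0<\ep<\frac12$, let $q$ be a power of $2$, and suppose that
$$1\le d\le \tfrac1{20}\,\ep^3\,q^{\ep^2/9}.$$
There is a deterministic algorithm which, given any $r:\F_q\to\F_2$, lists all words of $C(q,d)$ differing from $r$ in at most $(\frac12-\ep)q$ places. It uses $O(q^5)$ operations in $\F_q$, with an absolute implied constant.
\end{thm}

The same question may be asked for the quadratic character $\chi$ of a field of odd order. Here Kopparty corrects a fraction $\frac18-\ep$ of errors when $d\le\frac{\ep}{16}\sqrt q$ \cite[Thm.~3.1]{ko}. By a separate argument we obtain the best possible constant for unique decoding.

\begin{thm}\label{t-quad}
Let $q$ be odd, let $d\ge1$, and let $g\in\F_q[x]$ be monic and squarefree of degree at most $d$. Suppose that $r:\F_q\to\{0,\pm1\}$ differs from $\chi\circ g$ in at most $\frac q4-4d\sqrt q$ places. Then $g$ can be computed from $r$ and $d$ deterministically, in time polynomial in $q$.
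\end{thm}

The constant $\frac14$ cannot be increased, since the words of $g=1$ and $g=x$ differ in only $(q+1)/2$ places. We fix the following conventions.

\begin{notn}
In Sections \ref{s-filt} through \ref{s-list} we have $q=2^n$, and $V$ is the ring of functions $\F_q\to\F_q$. A function is {\bf Boolean} if it takes values in $\F_2$. We write $|f|$ for the number of points at which $f$ is nonzero.
\end{notn}

\begin{warn}
The exponent of $q$ allowed in Theorem \ref{t-main} depends on $\ep$. The lists remain small up to $d=o(\sqrt q)$, but we do not know how to compute them in that whole range. Nor do we go beyond unique decoding for the quadratic character.
\end{warn}

In Section \ref{s-filt} we associate to any filtration of $V$ a computable lower bound for the distance from a word to a code. Section \ref{s-cube} proves a combinatorial inequality which limits how many words can make this lower bound small at once. Section \ref{s-symbols} constructs a filtration to which the inequality applies, and Section \ref{s-list} uses it to determine the coefficients of the nearby codewords one at a time, from the top down. Section \ref{s-quad}, which is independent of the others, proves Theorem \ref{t-quad}.

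The closest earlier work is \cite{ko}, which turns Stepanov's method \cite{st} into a unique decoder for both kinds of character, for $d=o(\sqrt q)$. Section \ref{s-quad} uses Kopparty's type of interpolation space and his idea of reading the roots of $g$ from multiplicities modulo $q$. What is new there is a duality estimate, which allows a majority vote over the whole space. For list decoding, Kopparty and Saraf \cite{ks} give local algorithms for small-bias codes with polynomially many words, which covers constant $d$, and subexponential algorithms for general small-bias codes. The code $C(q,d)$ also lies in a Reed--Muller code of order about $\log_2 d$, but the radius of the decoders of \cite{gkz} tends to zero as the order grows.

Our proof of Theorem \ref{t-main} draws on three older ideas. Finding one coefficient at a time by a rank test is the voting method of Feng and Rao \cite{fr}. Matsumoto, Ruano and Geil \cite{mrg} extended it to a branching list decoder for algebraic geometry codes, without a polynomial bound on the number of branches; such a bound, for dual BCH codes, is our main point. The filtration exploits the thinness of the middle layer of a cube, as in Smolensky's lower bounds \cite{sm} and in the decoding of Reed--Muller codes from random errors in \cite{ssv}. Finally, the inequality of Section \ref{s-cube} is an analogue for subspaces of the average radius bounds of Blinovsky \cite{bl}.

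\section{Calculations in a Filtered Ring}\label{s-filt}

In this section we define a substitute for Hamming weight which is computable and which ignores functions that move a given filtration only slightly.

\begin{sit}
We are given an ordered basis of $V$, and an integer {\bf height} for each basis vector, nondecreasing along the order. Let $V_\lambda$ be the span of the basis vectors of height at most $\lambda$, and put $\gr V=\bigoplus_\lambda V_\lambda/V_{\lambda-1}$. The height $\hgt v$ of a nonzero $v\in V$ is the height of its leading (that is, last) basis vector, and $\hgt 0=-\infty$.
\end{sit}

\begin{defn}
A function $c\in V$ has {\bf shift at most $s$} if $cV_\lambda\subseteq V_{\lambda+s}$ for all $\lambda$. Its {\bf symbol} $[c]_s$ is then the induced endomorphism of $\gr V$ raising $\lambda$ by $s$.
\end{defn}

We have $[c]_s[c']_{s'}=[cc']_{s+s'}$, and $[c]_s=0$ if $c$ has shift at most $s-1$.

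\begin{defn}
For Boolean $f$ and an integer $s\ge0$, let $I_s(f)$ and $J_s(f)$ be the graded subspaces of $\gr V$ whose $\lambda$th pieces are the images of
$$V_\lambda\cap fV_{\lambda-s-1}\qquad\text{and}\qquad \{v\in V_\lambda: fv\in V_{\lambda+s}\}$$
respectively. Set $\nu_s(f)=\dim I_s(f)$.
\end{defn}

\begin{prop}\label{p-nu}
Let $f$ and $c$ be Boolean.
\begin{enumerate}
\item[(i)] We have $I_s(f)\subseteq J_s(f)$ and $\dim J_s(f)=q-\nu_s(f)$. Given the matrix of multiplication by $f$, the number $\nu_s(f)$ can be computed with $O(q^3)$ operations.
\item[(ii)] If $c$ has shift at most $s$, then $\nu_s(f)\le |f+c|$.
\item[(iii)] If $c$ has shift at most $\sigma$, where $\sigma>s$, then $[c]_\sigma J_s(f)\subseteq I_s(f+c)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $fv\in V_\lambda$, then $f\cdot fv=fv\in V_{\lambda+s}$. This gives the inclusion in (i).

Next, reduce the matrix of $f$ by subtracting multiples of earlier columns from later ones. In $O(q^3)$ operations we obtain a basis $v_1,\dots,v_q$ such that $v_m$ has the $m$th basis vector as its leading vector, and such that the nonzero $fv_m$ have distinct leading vectors. For $v=\sum x_mv_m$, no leading vectors can cancel in $v$ or in $fv$. Thus $\hgt v$ and $\hgt fv$ are the maxima of $\hgt v_m$ and of $\hgt fv_m$ over the $m$ with $x_m\ne0$.

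Call $m$ long if $\hgt fv_m>\hgt v_m+s$, and short otherwise. It follows that the classes of the $v_m$ with $m$ short form a basis of $J_s(f)$, while the classes of the $fv_m$ with $m$ long form a basis of $I_s(f)$. This proves (i). It also shows that $\nu_s(f)$ is at most the rank of multiplication by $f$, which is $|f|$.

In (ii), the definition gives $J_s(f)=J_s(f+c)$, so $\nu_s(f)=\nu_s(f+c)\le|f+c|$.

For (iii), suppose $v\in V_\lambda$ and $fv\in V_{\lambda+s}$. Then $(f+c)v$ lies in $V_{\lambda+\sigma}$ and is congruent to $cv$ modulo $V_{\lambda+\sigma-1}$. Since $\lambda\le(\lambda+\sigma)-s-1$, its class lies in $I_s(f+c)$.
\end{proof}

\section{An Inequality on the Cube}\label{s-cube}

We now show that inclusions of the kind in Proposition \ref{p-nu}(iii) force the spaces $I_s$ to be large on average. We first prove a statement about sets, and then reduce the linear statement to it.

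\begin{notn}\label{n-mu}
For $z\in\{0,1\}^k$, write $S_t(z)=\sum_{i\le t}(2z_i-1)$, with $S_0=0$. Let $\mu_k$ be the average of $\max_{t\le k}|S_t(z)|$ over all $z$, and put
$$\rho_k=\frac12\Bigl(1-\frac{\mu_k}{k+1}\Bigr).$$
\end{notn}

Thus $\rho_1=\rho_2=\frac14$ and $\rho_3=\frac9{32}$. Doob's $L^2$ maximal inequality for the simple random walk gives $\mu_k\le2\sqrt k$, and hence
\begin{equation}\label{e-rho}
\rho_k>\tfrac12-\tfrac1{\sqrt k}.
\end{equation}

\begin{lem}\label{l-cube}
Let $I_i\subseteq J_i\subseteq\{0,1\}^k$ for $0\le i\le k$. Suppose that whenever $0\le j<i\le k$ and $z_i=0$, the point $z'$ obtained by changing $z_i$ to $1$ satisfies
$$z\in J_j\ \Rightarrow\ z'\in I_i,\qquad\qquad z\in J_i\ \Rightarrow\ z'\in I_j.$$
Then $\sum_{i=0}^k\#(J_i\smallsetminus I_i)\le\mu_k2^k$.
\end{lem}

\begin{proof}
Let $\psi_i$, $u_i$ and $w_i$ be the indicator functions of $J_i\smallsetminus I_i$, of $J_0\cup\dots\cup J_i$ and of $I_0\cap\dots\cap I_i$. For $i\ge1$ and $z,z'$ as in the statement, we claim that
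$$\psi_i(z')\le u_i(z')-u_{i-1}(z),\qquad\qquad \psi_i(z)\le w_{i-1}(z')-w_i(z).$$
Indeed, if $u_{i-1}(z)=1$ then $z'\in I_i$, and both sides of the first inequality vanish. If $u_{i-1}(z)=0$ the inequality is clear. Likewise, if $w_{i-1}(z')=0$ then $z\notin J_i$, and both sides of the second inequality vanish. If $w_{i-1}(z')=1$ it is clear.

Adding over all pairs $z,z'$, we find $\sum_z\psi_i(z)\le\sum_z\tau_i(z)$, where
$$\tau_i(z)=\begin{cases}u_i(z)+w_{i-1}(z)-1&\text{if }z_i=1,\\ 1-u_{i-1}(z)-w_i(z)&\text{if }z_i=0.\end{cases}$$
It therefore suffices to show, for each $z$, that $\psi_0+\tau_1+\dots+\tau_k\le\max_t|S_t|$ at $z$. There are three cases.

If $z\in J_0\smallsetminus I_0$, then all $u_i=1$ and all $w_i=0$. Every $\tau_i$ vanishes, and the sum is $1=|S_1|$.

If $z\in I_0$, then $\psi_0=0$ and all $u_i=1$. Let $T$ be the first index with $w_T=0$. We have $\tau_i=2z_i-1$ for $i<T$, then $\tau_T=z_T$, and $\tau_i=0$ afterwards. The sum is thus $S_{T-1}$ or $S_T$. If there is no such $T$, it is $S_k$.

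If $z\notin J_0$, then $\psi_0=0$ and all $w_i=0$. Let $T$ be the first index with $u_T=1$. We have $\tau_i=1-2z_i$ for $i<T$, then $\tau_T=1-z_T$, and $\tau_i=0$ afterwards. The sum is thus $-S_{T-1}$ or $-S_T$. If there is no such $T$, it is $-S_k$.
\end{proof}

\begin{prop}\label{p-johnson}
Let $N_1,\dots,N_k$ be commuting endomorphisms of a finite-dimensional vector space $W$, with $N_i^2=0$, and put $D=2^k\rk(N_1\cdots N_k)$. For $0\le i\le k$, let $I_i\subseteq J_i$ be subspaces with $\dim I_i+\dim J_i=\dim W$. Suppose that for all $0\le j<i\le k$ there is an operator
$$L\in N_i+\operatorname{span}(N_1,\dots,N_{i-1})\quad\text{with}\quad LJ_j\subseteq I_i\ \text{ and }\ LJ_i\subseteq I_j.$$
Then $\sum_{i=0}^k\dim I_i\ge(k+1)\rho_kD$.
\end{prop}

\begin{proof}
Choose vectors $y_a$, for $1\le a\le D/2^k$, whose images under $N_1\cdots N_k$ are linearly independent. Write $N^z=\prod N_i^{z_i}$ for $z\in\{0,1\}^k$. The vectors $N^zy_a$ are linearly independent: in a nontrivial relation, take a $z$ of minimal support which occurs, and apply $\prod_{z_i=0}N_i$ to get a contradiction. Their span $W'$ has dimension $D$ and is stable under the $N_i$.

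Order the pairs $(a,z)$ first by $a$ and then by $\sum z_i2^i$. Suppose $v\in W'$ has leading pair $(a,z)$ with $z_i=0$, and let $L\in N_i+\operatorname{span}(N_1,\dots,N_{i-1})$. Then $Lv$ has leading pair $(a,z')$, with $z'$ as in Lemma \ref{l-cube}, because every other term is zero or smaller in the order.

For each fixed $a$, the sets of $z$ such that $(a,z)$ is a leading pair of an element of $I_i\cap W'$, respectively of $J_i\cap W'$, therefore satisfy the hypotheses of Lemma \ref{l-cube}. The dimension of a subspace is its number of leading pairs, so summing over $a$ gives
$$\sum_{i=0}^k\bigl(\dim(J_i\cap W')-\dim(I_i\cap W')\bigr)\le\mu_kD.$$
Since $J_i$ has codimension $\dim I_i$, the $i$th term is at least $D-2\dim I_i$. The assertion follows.
\end{proof}

\section{Symbols of Trace Functions}\label{s-symbols}

The aim of this section is to find a filtration in which the shift of a codeword reflects its degree, and in which $k$ suitable codewords have a product of symbols of rank nearly $q/2^k$. We cut the binary expansion of an exponent into $k$ blocks. The height will record the low digits of each block, together with a large bonus for its top digit.

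\begin{sit}\label{sit-blocks}
Fix $k,d\ge1$, put $\ell=\lfloor n/k\rfloor$ and $Q=2^\ell$, and assume that $3kd<\sqrt Q$. Set
$$R=2^{\lfloor(\ell-1)/2\rfloor},\qquad K=dR,$$
so that $\frac12\sqrt Q\le R\le\sqrt{Q/2}$. Let $Q_t=Q$ for $0\le t<k-1$, let $Q_{k-1}=q/Q^{k-1}\ge Q$, and put $A_t=Q_t/2R$. Both $R$ and the $A_t$ are integers greater than $d$.
\end{sit}

\begin{notn}
For $0\le t<k$, let $Z_t\in V$ be the function $x^{Q^t}$. Reading subscripts modulo $k$, we have $Z_t^{Q_t}=Z_{t+1}$. Put $\Theta_t=Z_{t-1}^{Q_{t-1}/2}$, so that $\Theta_t^2=Z_t$. Let $\F_0\subseteq\F_q$ be the fixed field of $\gamma\mapsto\gamma^Q$; it has at most $Q$ elements.
\end{notn}

The monomials $Z^m=\prod Z_t^{m_t}$ with $0\le m_t<Q_t$ are the functions $1,x,\dots,x^{q-1}$, so they form a basis of $V$. We give $Z^m$ the height $\sum_t\vp_t(m_t)$, where
$$\vp_t(R\alpha+\beta)=\beta+R\cdot\min\bigl(d,\ \max(0,\ \alpha-A_t+d)\bigr)\qquad(0\le\beta<R),$$
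and we order the basis by height, breaking ties arbitrarily. The second summand is $0$ for $\alpha\le A_t-d$, rises in steps of $R$, and equals $K$ for $\alpha\ge A_t$. In particular $\vp_t\ge0$, $\vp_t(0)=0$, and $\vp_t(m+1)\le\vp_t(m)+1$.

\begin{lem}\label{l-shift}
The function $Z_t$ has shift at most $1$. If $0\le a<Q_t$ and $R$ divides $a$, then $Z_t^a$ has shift at most $K$.
\end{lem}

\begin{proof}
Multiplying $Z^m$ by $Z_t$ resets a possibly empty run of maximal exponents to $0$, and then raises one exponent by $1$. This includes the case where all exponents are maximal, in which the product is $Z_t$. The height thus increases by at most $1$.

Now consider $Z_t^aZ^m$. If $m_t+a<Q_t$, the residue of $m_t$ modulo $R$ is unchanged, and the height increases by at most $K$. Otherwise the product is $Z_{t+1}Z^{m'}$, where $m'$ is obtained by replacing $m_t$ with $m_t+a-Q_t$. This number is smaller than $m_t$ and congruent to it modulo $R$. Hence $\hgt Z^{m'}\le\hgt Z^m$, and the height increases by at most $1\le K$.
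\end{proof}

\begin{prop}\label{p-symbol}
Let $h=\sum_{b'=0}^b\gamma_{b'}x^{2b'+1}$, where $2b+1\le d$. Then $\Tr h$ has shift at most $K+b$. If $b\ge1$ and $\delta=\sqrt{\gamma_b}$, then
$$[\Tr h]_{K+b}=\Bigl[\ \sum_{t=0}^{k-1}\delta^{Q^t}\Theta_tZ_t^{\,b}\ \Bigr]_{K+b}.$$
\end{prop}

\begin{proof}
It is enough to treat $h=\gamma x^j$ with $j=2b+1$, since the lower terms will then have shift less than $K+b$. We have
$$\Tr h=\sum_{t=0}^{k-1}\ \sum_{1\le 2^i<Q_t}\gamma^{2^iQ^t}Z_t^{\,j2^i}.$$
If $2^i<R$, the corresponding term has shift at most $j2^i<K$. If $2^i\ge R$, write $j2^i=a+b''Q_t$ with $0\le a<Q_t$. Then $R$ divides $a$, so $Z_t^{j2^i}=Z_t^aZ_{t+1}^{b''}$ has shift at most $K+b''$ by Lemma \ref{l-shift}.

For $2^i=Q_t/2$ we have $b''=b$, and the term is $\delta^{Q^{t'}}\Theta_{t'}Z_{t'}^b$, where $t'\in\{0,\dots,k-1\}$ is congruent to $t+1$ modulo $k$. For smaller $i$ we have $b''\le\lfloor b/2\rfloor$, which is less than $b$ when $b\ge1$.
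\end{proof}

\begin{prop}\label{p-free}
Let $h_1,\dots,h_k$ be polynomials of degree at most $d$ having only odd powers of $x$, with leading terms $\gamma_ix^{2b_i+1}$, where $1\le b_1\le\dots\le b_k$. Suppose that for each $b$, the $\gamma_i$ with $b_i=b$ are linearly independent over $\F_0$. Then the symbols $N_i=[\Tr h_i]_{K+b_i}$ commute, have square zero, and satisfy
$$2^k\rk(N_1\cdots N_k)\ge\Bigl(1-\frac{3kd}{\sqrt Q}\Bigr)q.$$
\end{prop}

\begin{proof}
Symbols commute because $V$ is commutative. Since $(\Tr h_i)^2=\Tr h_i$ has shift less than $2(K+b_i)$, we have $N_i^2=0$.

Put $\delta_i=\sqrt{\gamma_i}$, and expand $N_1\cdots N_k$ using Proposition \ref{p-symbol}. Each $\Theta_t$ has shift at most $K$, while $\Theta_t^2=Z_t$ has shift at most $1<2K$. So the terms with a repeated $\Theta_t$ contribute nothing. As the characteristic is $2$, the product is the symbol, for the shift $kK+\sum b_i$, of
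$$\Theta_0\cdots\Theta_{k-1}\,P(Z_0,\dots,Z_{k-1}),\qquad P=\det\bigl(\delta_i^{Q^t}X_t^{b_i}\bigr)_{1\le i\le k,\ 0\le t<k}.$$

The polynomial $P$ is nonzero. Indeed, the coefficient of $\prod_iX_{i-1}^{b_i}$ is a product of determinants $\det(\delta_i^{Q^t})$, one for each value $b$, in which $i$ runs over the indices with $b_i=b$ and $t$ runs over equally many consecutive integers. These are Moore determinants for the automorphism $\gamma\mapsto\gamma^Q$. They do not vanish, because the $\delta_i$ in question are independent over its fixed field. Note also that $P$ is homogeneous of degree $\sum b_i$, and has degree at most $(d-1)/2$ in each variable.

Let $\Omega$ be the set of $m$ for which every $m_t=R\alpha_t+\beta_t$ satisfies
$$0\le\alpha_t\le A_t-d,\qquad 0\le\beta_t<R-\tfrac{d-1}2.$$
For $m\in\Omega$ and $0\le b\le(d-1)/2$, we have $m_t+Q_t/2+b<Q_t$ and
$$\vp_t(m_t+Q_t/2+b)=\vp_t(m_t)+K+b.$$
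Thus multiplying $Z^m$ by any monomial of $\prod_tZ_t^{Q_t/2}\cdot P$ involves no reduction of exponents, and raises the height by exactly $kK+\sum b_i$. On the span of the classes of these $Z^m$, the operator $N_1\cdots N_k$ is therefore multiplication by a nonzero element of a polynomial ring, and so is injective. Finally,
$$2^k\,\#\Omega\ \ge\ \prod_t2(A_t-d)\Bigl(R-\frac d2\Bigr)\ \ge\ q\Bigl(1-k\Bigl(\frac{2dR}Q+\frac d{2R}\Bigr)\Bigr),$$
and $2dR/Q+d/2R\le(\sqrt2+1)d/\sqrt Q$.
\end{proof}

\section{Application to Dual BCH Codes}\label{s-list}

We remain in Situation \ref{sit-blocks}, and fix a Boolean function $r$ and a number
\begin{equation}\label{e-radius}
e<\rho_k\Bigl(1-\frac{3kd}{\sqrt Q}\Bigr)q.
\end{equation}
Put $B=\lfloor(d-1)/2\rfloor$. Since $\Tr(\gamma x^{2j})=\Tr(\sqrt\gamma\,x^j)$, every word of $C(q,d)$ has the form
\begin{equation}\label{e-word}
c=c_*+\Tr\sum_{b=0}^B\gamma_bx^{2b+1},\qquad c_*\in\F_2.
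\end{equation}

\begin{notn}
For $0\le b\le B$, let $H_b$ be the $\F_q$-span of the $x^{2b'+1}$ with $b<b'\le B$, and put
$$\sL_b=\{h\in H_b:\ \nu_{K+b}(r+\Tr h)\le e\}.$$
\end{notn}

These sets contain the truncations of all nearby codewords, and membership in them can be tested. The essential point is that they are small.

\begin{prop}\label{p-list}
We have $\#\sL_b\le Q^{k-1}$ for every $b$.
\end{prop}

\begin{proof}
Choose a basis of $\F_q$ over $\F_0$. This gives $\F_0$-coordinates on $H_b$, which we order so that those belonging to lower powers of $x$ come first. The lead of a nonzero element is the position of its last nonzero coordinate.

We claim that any subset of $H_b$ with more than $(\#\F_0)^{k-1}$ elements contains $h_0,\dots,h_k$ for which there are positions $\pi_1<\dots<\pi_k$ such that $h_i-h_j$ has lead $\pi_i$ whenever $j<i$. For $k=1$, any two distinct elements will do. For $k>1$, let $\pi_k$ be the last coordinate which is not constant on the subset. Some value of this coordinate is taken by more than $(\#\F_0)^{k-2}$ elements. Choose $h_0,\dots,h_{k-1}$ among them by induction, and let $h_k$ be an element taking another value. This proves the claim.

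Suppose now that $\#\sL_b>Q^{k-1}$, and choose such $h_0,\dots,h_k$ in $\sL_b$. For $i\ge1$, let $\gamma_ix^{2b_i+1}$ be the leading term of $h_i-h_0$. Then $b<b_1\le\dots\le b_k$. The $\gamma_i$ with a common value of $b_i$ have distinct leads, so they are independent over $\F_0$. Hence Proposition \ref{p-free} applies to the operators
$$N_i=[\Tr(h_i-h_0)]_{K+b_i}.$$

Put $s=K+b$ and $f_i=r+\Tr h_i$. For $j<i$, the function $f_i+f_j=\Tr(h_i-h_j)$ has shift at most $K+b_i$, which exceeds $s$. Its symbol $L$ is $N_i+N_j$ if $j\ge1$ and $b_j=b_i$, and is $N_i$ otherwise. By Proposition \ref{p-nu}(iii),
$$LJ_s(f_j)\subseteq I_s(f_i)\qquad\text{and}\qquad LJ_s(f_i)\subseteq I_s(f_j).$$
Together with Proposition \ref{p-nu}(i), this verifies the hypotheses of Proposition \ref{p-johnson} for $W=\gr V$. We conclude that
$$(k+1)e\ \ge\ \sum_{i=0}^k\nu_s(f_i)\ \ge\ (k+1)\rho_k\Bigl(1-\frac{3kd}{\sqrt Q}\Bigr)q,$$
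contradicting \eqref{e-radius}.
\end{proof}

We can now give the general form of our result.

\begin{thm}\label{t-general}
Let $q=2^n$ and $k,d\ge1$, put $Q=2^{\lfloor n/k\rfloor}$, and let $\rho_k$ be as in Notation \ref{n-mu}. Suppose that $0\le e<\rho_k(1-3kd/\sqrt Q)q$. Then for any $r:\F_q\to\F_2$, the words $c\in C(q,d)$ with $|r+c|\le e$ can be listed deterministically with $O(q^5)$ operations in $\F_q$. The implied constant is absolute.
\end{thm}

\begin{proof}
The hypothesis implies $3kd<\sqrt Q$, so we are in Situation \ref{sit-blocks}. Start with $\sM_B=\{0\}$, and for $b=B,B-1,\dots,1$ compute
$$\sM_{b-1}=\{h+\gamma x^{2b+1}:\ h\in\sM_b,\ \gamma\in\F_q\}\cap\sL_{b-1}.$$
Then form the words $c_*+\Tr(h+\gamma x)$ with $h\in\sM_0$, $\gamma\in\F_q$ and $c_*\in\F_2$, and output those within distance $e$ of $r$.

To see that nothing is missed, let $c$ be as in \eqref{e-word} with $|r+c|\le e$, and put $h^{(b)}=\sum_{b'>b}\gamma_{b'}x^{2b'+1}$. By Proposition \ref{p-symbol}, the function $c+\Tr h^{(b)}$ has shift at most $K+b$. Proposition \ref{p-nu}(ii) then gives $\nu_{K+b}(r+\Tr h^{(b)})\le|r+c|\le e$. So $h^{(b)}\in\sL_b$ for all $b$, and by descending induction $h^{(b)}\in\sM_b$. Hence $c$ is output.

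By Proposition \ref{p-list}, each $\sM_b$ has at most $Q^{k-1}$ elements. Since $B<Q$ and $Q^k\le q$, there are at most $q^2$ membership tests in all. Each requires one interpolation, to write down the matrix of $r+\Tr h$, and one application of Proposition \ref{p-nu}(i), for a cost of $O(q^3)$. The last step examines at most $2q^2$ words, each at a cost of $O(q^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Take $k=\lceil4/\ep^2\rceil$. Since $\ep<\frac12$, we have $k<17/(4\ep^2)$, and so
$$\sqrt Q\ \ge\ q^{1/(2k)}/\sqrt2\ \ge\ q^{\ep^2/9}/\sqrt2.$$
The bound on $d$ now gives $3kd/\sqrt Q\le\frac{51\sqrt2}{80}\,\ep<\ep$. By \eqref{e-rho} we have $\rho_k>(1-\ep)/2$. Thus
$$\rho_k\bigl(1-3kd/\sqrt Q\bigr)>\tfrac12(1-\ep)^2>\tfrac12-\ep,$$
and Theorem \ref{t-general} applies with $e=(\frac12-\ep)q$.
\end{proof}

\begin{rem}
For $k=1$, Theorem \ref{t-general} corrects any number of errors below $\frac q4-\frac34d\sqrt q$. For $k=3$ and $d=o(q^{1/6})$, it gives the relative radius $\frac9{32}-o(1)$. As the running time does not depend on $k$, we may also let $k$ grow, obtaining the relative radius $\frac12-o(1)$ whenever $d=q^{o(1)}$.
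\end{rem}

\section{The Quadratic Character}\label{s-quad}

In this section $q$ is odd, and the notation of the preceding sections is released. We compute from $r$ a linear series on the affine line, and recognize the roots of $g$ from its vanishing sequences.

\begin{sit}
We assume the hypotheses of Theorem \ref{t-quad}, which imply $\sqrt q\ge16d$. Put
$$h=\tfrac{q-1}2,\quad c=\lceil\sqrt q/2\rceil,\quad M=2c,\quad u=h-Md-c,\quad v=c-d.$$
Then $u,v>0$ and $c+d\le M\le h$. Replace any zero values of $r$ by $1$. Let $s:\F_q\to\{\pm1\}$ agree with $\chi\circ g$ away from the roots of $g$, and with $r$ at the roots. The set $B=\{a:r(a)\ne s(a)\}$ then has at most $\frac q4-4d\sqrt q$ elements.
\end{sit}

\begin{notn}
Let $\sJ=\prod_{a\in\F_q}\F_q[T]/(T^M)$. A polynomial $F$ defines the element $(F(a+T))_a$ of $\sJ$, and functions on $\F_q$ act componentwise. Let $\sT_m\subseteq\sJ$ consist of the elements in which the coefficient of each $T^i$ is given by a polynomial in $a$ of degree less than $m$. Note that $\sT_m\sT_{m'+1}\subseteq\sT_{m+m'}$. For $f:\F_q\to\{\pm1\}$, put
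$$S(f)=\{F\in\F_q[x]:\ \deg F<cq,\ fF\in\sT_h\}.$$
For a space $U$ of polynomials, $U_B$ denotes the subspace vanishing to order at least $M$ at every point of $B$.
\end{notn}

The space $S(r)$ can be computed by linear algebra. We compare it with
$$\sE=\{G(x)E(x,x^q):\ \deg_xE<u,\ \deg_yE<v\},\qquad G=g^{h+M},$$
where $E$ runs over $\F_q[x,y]$. Since $u\le q$, we have $\dim\sE=uv$.

\begin{lem}\label{l-noiseless}
We have $\sE\subseteq S(s)$ and $\dim S(s)\le(c+d)(h+Md)$.
\end{lem}

\begin{proof}
Expanding $g(x+T)^{h+M}$ in powers of $g(x+T)-g(x)$, we see that for $i<M$ the coefficient of $T^i$ is $g^h\cdot g^{M-i}g_i$, with $g_i$ a polynomial of degree at most $id$. At $a\in\F_q$, either $g(a)^h=s(a)$ or $g(a)^{M-i}=0$. Hence $sG\in\sT_{Md+1}$. Also $\deg G\le dq$.

The expansion of $E(x,x^q)$ at $a$ is $E(a+T,a)$ modulo $T^M$, so $E(x,x^q)\in\sT_{u+v}$. Its degree is less than $vq$. As $u+v+Md\le h$ and $v+d=c$, we obtain the inclusion.

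If $F\in S(s)$, then $GF=(sG)(sF)$ lies in $\sT_{h+Md}$ and has degree less than $(c+d)q$. It is therefore determined by the coefficients of $T^0,\dots,T^{c+d-1}$ in its image in $\sJ$. Each of these ranges over a space of dimension at most $h+Md$.
\end{proof}

The series $S(r)$ may contain polynomials outside $\sE$. However, duality shows that more than half of its dimension comes from $\sE$.

\begin{prop}\label{p-majority}
We have $\sE_B\subseteq S(r)$ and $\dim S(r)<2\dim\sE_B$.
\end{prop}

\begin{proof}
Since $r=s$ off $B$, we have $S(r)_B=S(s)_B\supseteq\sE_B$. Moreover $S(s)_B\cap\sE=\sE_B$, so
\begin{equation}\label{e-kernel}
\dim S(r)_B\le\dim\sE_B+\dim S(s)-\dim\sE.
\end{equation}

For $F,H\in\sJ$, let $\langle F,H\rangle_a$ be the coefficient of $T^{M-1}$ in the $a$th component of $FH$. This is a perfect pairing on that component. Now take $F\in S(r)$ and $H\in\sE$. As $M$ is even and $M<q$, the number $\langle F,H\rangle_a$ is the residue at $a$ of $FH\,dx/(x^q-x)^M$. This form is regular at infinity, because $\deg FH\le Mq-2$. Hence
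$$\sum_a\langle F,H\rangle_a=0.$$
On the other hand, $rF$ and $sH$ lie in $\sT_h$, so $r(a)s(a)\langle F,H\rangle_a$ is given by a polynomial in $a$ of degree at most $q-3$. Its sum over $\F_q$ vanishes as well. Subtracting the two sums and dividing by $2$, we get $\sum_{a\in B}\langle F,H\rangle_a=0$.

The images of $S(r)$ and $\sE$ in the product of the components over $B$ are thus orthogonal, and so
$$(\dim S(r)-\dim S(r)_B)+(\dim\sE-\dim\sE_B)\le M\,\#B.$$
Combining this with \eqref{e-kernel}, we find
$$\dim S(r)-2\dim\sE_B\ \le\ M\,\#B-\bigl(2\dim\sE-\dim S(s)\bigr).$$
By Lemma \ref{l-noiseless},
$$2\dim\sE-\dim S(s)\ \ge\ 2uv-(c+d)(h+2cd)\ \ge\ ch-3dh-8c^2d.$$
Dividing by $M=2c$ gives
$$\frac h2-\frac{3dh}{2c}-4cd\ \ge\ \frac{q-1}4-\frac72d\sqrt q-4d\ >\ \frac q4-4d\sqrt q\ \ge\ \#B,$$
where the strict inequality uses $\sqrt q\ge16$. This proves the proposition.
\end{proof}

For $\alpha\in\overline\F_q$, the {\bf vanishing sequence} of $S(r)$ at $\alpha$ is the set of orders at $\alpha$ of the nonzero elements of $S(r)\otimes\overline\F_q$. It has $\dim S(r)$ terms.

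\begin{prop}\label{p-roots}
We have $g(\alpha)=0$ if and only if more than half of the terms of the vanishing sequence at $\alpha$ have least nonnegative residue modulo $q$ greater than $q/2$.
\end{prop}

\begin{proof}
By Proposition \ref{p-majority}, more than half of the terms are orders of elements of $\sE\otimes\overline\F_q$. The expansion $E(\alpha+T,\alpha^q+T^q)$ involves only powers $T^{i+qj}$ with $0\le i<u$. If $g(\alpha)\ne0$, these orders therefore have residues in $[0,u)$, and $u<q/2$. If $g(\alpha)=0$, then $G$ vanishes to order exactly $h+M$, since $g$ is squarefree. The residues then lie in $[h+M,\,h+M+u)$, which is contained in $(q/2,q)$.
\end{proof}

It remains to find a short list of points to which the test should be applied. For this we use the generalized Wronskian, as in \cite{sv}.

\begin{proof}[Proof of Theorem \ref{t-quad}]
Compute a basis $F_1,\dots,F_N$ of $S(r)$. Form the matrix over $\F_q[x]$ whose $i$th row, for $0\le i<cq$, consists of the coefficients of $T^i$ in the $F_j(x+T)$. At any $\alpha$ this matrix has rank $N$, and the vanishing sequence is the set of $i$ for which the $i$th row is independent of the earlier rows. Let $i_1<\dots<i_N$ be the corresponding indices over $\F_q(x)$, and let $\Delta\ne0$ be the determinant of those rows.

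If $\Delta(\alpha)\ne0$, then every initial segment of rows has the same rank at $\alpha$ as over $\F_q(x)$. So the vanishing sequence at $\alpha$ is $i_1,\dots,i_N$. There are points $\alpha$ with $\Delta(\alpha)g(\alpha)\ne0$, so this sequence fails the test of Proposition \ref{p-roots}. Every root of $g$ is consequently a root of $\Delta$.

The size of the matrix and the degrees of its entries are polynomial in $q$, so $\Delta$ can be computed in polynomial time. Factor it by Berlekamp's algorithm \cite{be}, which is deterministic and polynomial in $q$ and the degree. For each monic irreducible factor $\pi$, compute the vanishing sequence at a root of $\pi$ by linear algebra over $\F_q[x]/(\pi)$. By Proposition \ref{p-roots}, the product of the distinct factors which pass the test is $g$.
\end{proof}

\end{document}
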